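# Equiangular tight frames with near-optimal restricted isometry exist in every large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $d$, we prove that there is a complex $d\times 2d$ equiangular tight frame with the restricted isometry property of order $cd/\log^4 d$. This answers a question of Jasper, Mixon and Fickus, with an order that is optimal up to the logarithmic factor. It also proves the $d\times2d$ conjecture of Fallon and Iverson, and its strong form due to Iverson, Jasper and Mixon, in all but finitely many dimensions.

## 1. Introduction

A matrix $\Phi\in\mathbb C^{d\times N}$ with unit columns is an *equiangular tight frame* (ETF) if $\Phi\Phi^*=(N/d)I$ and the off-diagonal entries of $\Phi^*\Phi$ have equal modulus. Equivalently, its coherence attains the Welch bound. The restricted isometry constant $\delta_m(\Phi)$ is the largest norm of an $m\times m$ principal submatrix of $\Phi^*\Phi-I$. We address two problems.

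**Restricted isometry.** When $N/d$ is bounded away from 1, coherence controls $\delta_m$ only for $m=O(\sqrt d)$. Jasper, Mixon and Fickus [JMF] showed that Steiner, Kirkman and McFarland ETFs fail beyond this order, and asked whether any ETF does better. The Paley ETF is known to do better under unproved number-theoretic conjectures [BMM, Sa]. To our knowledge, no ETF family in this regime was known unconditionally to reach order $d^{1/2+\varepsilon}$. Explicit matrices that are not ETFs reach order $d^{1/2+\varepsilon}$ [BDFKK] and, recently, $d^{2/3-o(1)}$ [KM].

**Existence.** Fallon and Iverson [FI] conjectured that a $d\times2d$ ETF exists for every $d$. Iverson, Jasper and Mixon [IJM] conjectured that it can be taken *2-circulant*, that is, made of two circulant blocks. Their strong conjecture says that for $d\ne4$ there is a manifold of such frames of dimension $\lceil3d/2\rceil$. They verified these conjectures for $d\le165$. Algebraic constructions cover various infinite families of dimensions [FI, IJM, Gl], but not all large ones.

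**Theorem 1.** *There are absolute constants $d_0$ and $C$ such that for every $d\ge d_0$ there is a 2-circulant $d\times2d$ ETF $\Phi$ with the following properties.*

1. *For every $m$,*
$$\delta_m(\Phi)\le C\sqrt{m/d}\,\log^2d+Cd^{-1/100}.$$
2. *Near $\Phi$, the 2-circulant $d\times 2d$ ETFs form a smooth manifold of real dimension $\lceil3d/2\rceil$.*

For fixed $\delta>0$ and large $d$, this gives $\delta_m\le\delta$ whenever $m\le c\delta^2d/\log^4d$. No matrix with $d$ rows has $\delta_{d+1}<1$. The proof is probabilistic and $d_0$ is very large, so we obtain neither explicit frames nor the conjectures for $165<d<d_0$.

**Method.** We need a vector that lies on a product of circles in the time domain and on a product of spheres in the frequency domain. We run a diffusion on each product and couple the two so that they stay within Euclidean distance $d^{o(1)}$ (Sections 3–6). A deterministic argument then produces an exact solution nearby (Section 7).

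Tangential random motion is inspired by discrepancy walks [LM] and Hessian descent [MS]. The alternating products in the coupling are suggested by orthogonal approximate message passing [MP] and free liberation [Vo]. The final minimization follows the idea of Ekeland's variational principle.

**Conventions.** Throughout, $d$ is large and $c,C$ are positive absolute constants. We write $\mathcal E$ for a bound of the form $\exp(C\log^{2/3}d)$, where $C$ may change between occurrences. Thus $\mathcal E=d^{o(1)}$, and $\mathcal E$ absorbs powers of $\log d$. The Euclidean or operator norm is $\|\cdot\|$, the Frobenius norm is $\|\cdot\|_F$, and the trace norm is $\|\cdot\|_{\rm tr}$. *Overwhelming probability* means probability at least $1-e^{-c\log^2d}$.

## 2. Reformulation

We use the unitary Fourier transform on $\mathbb Z_d$. Let $V$ be the real Hilbert space of pairs $z=(a,b)$ of functions $\mathbb Z_d\to\mathbb C$ with $a(-x)=\overline{a(x)}$. It has dimension $3d$ and two orthogonal decompositions into *blocks*:
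$$V=V_0\oplus\bigoplus_{i\in I_1}V_i=\bigoplus_{\xi\in I_2}V_\xi .$$

- **Type 1.** Each coordinate $b(x)$ gives a plane $V_i$, with $\rho_i=1$. Each pair $a(x),a(-x)$ with $2x\neq0$ gives a plane $V_i$, with $\rho_i=\sqrt2$. The remaining one or two real coordinates form $V_0$. The index $0$ has type 1 but is not in $I_1$.
- **Type 2.** Each frequency $\xi$ gives $V_\xi\cong\mathbb R^3$, with coordinates $(\hat a(\xi),\operatorname{Re}\hat b(\xi),\operatorname{Im}\hat b(\xi))$ and $\rho_\xi=\rho:=\sqrt{2-1/d}$.

Put $\mathcal I=I_1\sqcup I_2$. Write $\Pi_i$ for the projection onto $V_i$, and put $z_i=\Pi_iz$ and $X_{ij}=\Pi_iX\Pi_j$. For blocks of different types,
$$\|\Pi_i\Pi_j\|\le\sqrt{2/d}.\tag{1}$$
A *scaling* is an operator $[s,t]:(a,b)\mapsto(sa,tb)$ with $s,t$ real. It is block diagonal in both decompositions, and acts on each $V_\xi$ as $\operatorname{diag}(s,t,t)$.

Let $\mathcal A\subset V$ be the affine space defined by $a(0)=0$ and, for even $d$, by $a(d/2)=1$. Let
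$$\mathcal Z=\{z\in\mathcal A:\ \|z_i\|=\rho_i\text{ for all }i\in\mathcal I\}.$$
By Parseval's identity, every $z\in\mathcal A$ satisfies
$$\sum_{i\in I_1}(\|z_i\|^2-\rho_i^2)=\sum_{\xi\in I_2}(\|z_\xi\|^2-\rho_\xi^2).\tag{2}$$

Suppose the two circulant blocks of $\Phi$ have eigenvalues $\varphi_1(\xi),\varphi_2(\xi)$. Tightness says that each row vector $\varphi=(\varphi_1(\xi),\varphi_2(\xi))$ has norm $\sqrt2$. The formula
$$\varphi^*\varphi=I+\frac1\rho\begin{pmatrix}\hat a(\xi)&\hat b(\xi)\\ \overline{\hat b(\xi)}&-\hat a(\xi)\end{pmatrix}\tag{3}$$
then defines the Hopf fibration onto the sphere $\|z_\xi\|=\rho$. It gives
$$\Phi^*\Phi=I+\frac1{\sqrt{2d-1}}\begin{pmatrix}A&B\\B^*&-A\end{pmatrix},$$
where $A,B$ are the circulant matrices of $a,b$. So $\Phi$ is an ETF exactly when $a(0)=0$ and all other values of $a$ and $b$ are unimodular.

Consequently, apart from the locally constant choice $a(d/2)=\pm1$, the 2-circulant ETFs form a bundle over $\mathcal Z$ whose fibre is a $d$-dimensional torus.

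## 3. Diffusions on a single block

On a frequency block write $y_\xi=\sqrt2\,\omega$ with $\omega\in S^2$, and let $T=T_\xi=I-\omega\omega^{\mathsf T}$. For $\beta>0$ put
$$S=[2,\,2+\beta],\qquad Q_\xi=2\,T\,[1+\beta,\,1]\,T.$$
Consider the diffusion with drift $-\frac12Sy_\xi$ and covariance rate $Q_\xi$. Since $Q_\xi y_\xi=0$ and $\operatorname{tr}Q_\xi=\langle y_\xi,Sy_\xi\rangle$, it stays on the sphere. It is elliptic there and commutes with rotations about the first axis.

The coordinate $x=\omega_1$ has drift $-x$ and variance rate $v(x)=(1-x^2)(1+\beta(1-x^2))$. Its invariant density is proportional to $p(x)=(1+\beta(1-x^2))^{-2}$, because $(vp)'=-2xp$. Put $\kappa=\beta/(1+\beta)$ and $\ell=\kappa^{-1/2}\operatorname{artanh}\sqrt\kappa$. Integration gives
$$\mathbb E\,\omega_1^2=\frac{1+\beta-\ell}{\kappa(1+\beta+\ell)}.$$
This equals $0.464\ldots$ at $\beta=1$ and $0.543\ldots$ at $\beta=2$. Fix $\beta\in(1,2)$ with $\mathbb E\,\omega_1^2=1/2$. Then $\mathbb E\,y_\xi y_\xi^{\mathsf T}=[1,\frac12]$, and stationarity of this second moment gives
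$$\mathbb E\,Q_\xi=2K,\qquad K:=[1,\,(2+\beta)/4].$$

For $i\in I_1$, let $y_i$ lie on the circle of radius $\rho_i$ in $V_i$, with tangent projection $T_i$. Use drift $-\frac12Sy_i$ and covariance rate $Q_i=4KT_i$. This is Brownian motion on the circle. For both types,
$$Q_iy_i=0,\qquad \operatorname{tr}Q_i=\langle y_i,Sy_i\rangle.\tag{4}$$

Write $P_t$ for the semigroups of these diffusions. There are only three of them, each elliptic on a compact connected manifold. Hence there is an absolute $\gamma>0$ such that
$$\|P_tf\|_{C^1}\le Ce^{-\gamma t}\|f\|_{C^1}\tag{5}$$
for every smooth $f$ with invariant mean zero.

**Lemma 2.** *There are a positive scaling $\Sigma$, a constant $\delta\in(0,1)$ and a smooth matrix function $G(\omega)$, equivariant under rotations about the first axis, such that:*

- *$\mathbb E\,G=I$;*
- *$G\Sigma$ is a positive multiple of $T$, and $G\Sigma\le(2-\delta)\Sigma$;*
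- *$D:=Q_\xi-GKG^{\mathsf T}$ satisfies $cT\le D\le CT$.*

*Proof.* For small $\varepsilon>0$ take
$$\Sigma=\mathbb E[(1+\varepsilon\omega_1^2)T],\qquad G=(1+\varepsilon\omega_1^2)T\Sigma^{-1}.$$
We have $\mathbb E\,T=[\frac12,\frac34]$ and $\|T[1,\frac23]T\|=1-\omega_1^2/3$. For $\varepsilon\le1/3$ it follows that $(1+\varepsilon\omega_1^2)T\le2\mathbb E\,T<2\Sigma$. At $\varepsilon=0$,
$$D=T\,[\,2\beta-2,\ (10-4\beta)/9\,]\,T.$$
Both entries are positive, so the last assertion holds for small $\varepsilon$ by continuity. ∎

Given a state $y=(y_i)_{i\in\mathcal I}$, regard $G$ and $D$ as block-diagonal operators of type 2 on $V$. Define
$$Y=G-I,\qquad R=0_{V_0}\oplus\bigoplus_{i\in I_1}(2T_i-I).$$
Their blocks have invariant mean zero. Let $Y_t,R_t$ be obtained by applying $P_t$ to each block. Explicitly, $R_t=e^{-2tS}R$.

All $Y_t$ and $R_t$ are self-adjoint contractions for the inner product $\langle\Sigma^{-1}\cdot,\cdot\rangle$. Therefore
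$$\text{every product of operators }Y_t,R_t\text{ has norm at most }C.\tag{6}$$

By equivariance, the map $\mathcal M_t(Z)=\mathbb E[Y_tZY_t^{\mathsf T}]$ sends scalings to scalings. We have $K_0:=\mathbb E\,D=K-\mathcal M_0(K)>0$. Thus $\mathcal M_0(K)\le\mu K$ for an absolute $\mu\in(0,1)$. Jensen's inequality gives $\mathcal M_t\le\mathcal M_0$ on positive scalings. Hence
$$\mathcal M_t^j(K)\le\mu^jK,\qquad\sum_{j\ge0}\mathcal M_0^j(K_0)=K.\tag{7}$$
By duality, the powers of $Z\mapsto\mathbb E[Y_t^{\mathsf T}ZY_t]$ on scalings are also $O(\mu^j)$.

## 4. The coupling

Let $k=O(\log d)$ be the least integer with $\mu^{k/4}\le1/d$. Put $\theta_j=\min(1,2-j/k)$ for $0\le j\le2k$, and define
$$U=\sum_{j=0}^{2k-1}\theta_j(YR)^j,\quad H=\sum_{j=0}^{2k-1}\theta_{j+1}R(YR)^j,\quad L=U+H,\quad\Lambda=LD^{1/2}.$$
There are two useful expressions for $L$:
$$L=I+GH=(I+R)U-\frac1k\sum_{j=k}^{2k-1}R(YR)^j.\tag{8}$$
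The first shows that the range of $\Lambda$ is tangent to all the spheres. The second will show that it is almost tangent to all the circles.

**Lemma 3.** *For every state, $\|\Lambda\|\le C$.*

*Proof.* Complexify $V$ and use the inner product $\langle\Sigma^{-1}\cdot,\cdot\rangle$, in which $0\le G\le2-\delta$. Let $n$ be in the range of $G$, and write $n=Gn'$ with $\|n'\|\le C\|n\|$. For $|\zeta|<1$ set
$$x=(I-\zeta YR)^{-1}n,\qquad w=\zeta Rx,\qquad v=n+Gw=x+w.$$
Since $\|w\|\le\|x\|=\|v-w\|$, we have $2\operatorname{Re}\langle v,w\rangle\le\|v\|^2$. Since $v=G(w+n')$,
$$\|v\|^2\le(2-\delta)\langle v,w+n'\rangle\le(1-\delta/2)\|v\|^2+2\|v\|\|n'\|.$$
So the analytic function $v(\zeta)=n+\sum_{j\ge1}\zeta^jGR(YR)^{j-1}n$ is bounded by $C\|n\|$ on the disc, and so are its Fejér means. As $\theta_j=2(1-j/2k)_+-(1-j/k)_+$, the vector $Ln$ is twice one Fejér mean at $\zeta=1$ minus another. ∎

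Fix smooth bounded functions $\phi,\psi$ on $[0,\infty)$ such that $x\phi(x)^2+\psi(x)^2=1$, with $\phi(x)=x^{-1/2}$ and $\psi(x)=0$ for $x\ge1/2$. Taking inverses on the tangent spaces, put $\widetilde Q_i=Q_i^{-1/2}(\Lambda\Lambda^{\mathsf T})_{ii}Q_i^{-1/2}$. Let $\mathsf B$ and $\mathsf B_i$ be independent standard Brownian motions in $V$ and $V_i$. Consider the system
$$dy_i=-\tfrac12Sy_i\,ds+dM_i,\qquad
dM_i=Q_i^{1/2}\Big(\phi(\widetilde Q_i)Q_i^{-1/2}\Pi_i\Lambda\,d\mathsf B+\psi(\widetilde Q_i)\,d\mathsf B_i\Big).\tag{9}$$
Let $\Omega=(\Omega_{ij})_{i,j\in\mathcal I}$ be the joint covariance rate of the $M_i$. By construction and Lemma 3,
$$\Omega_{ii}=Q_i,\qquad\|\Omega\|\le C,\qquad\|\Omega_{ij}\|\le C\|(\Lambda\Lambda^{\mathsf T})_{ij}\|\quad(i\ne j).\tag{10}$$
By (4), this is a diffusion with smooth coefficients on a compact product of circles and spheres. Take a stationary solution $(y(s))_{s\le0}$. In the joint filtration, each $y_i$ is exactly the diffusion of Section 3.

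## 5. Alternating products

A *letter of type $\alpha$* is a block-diagonal operator $X=\bigoplus_{i\in I_\alpha}f_i(y_i)$, where the $f_i$ are deterministic smooth matrix functions with mean zero and bounded $C^1$ norm. Letters of type 1 vanish on $V_0$. A *word* is a product of at most $10k$ letters of alternating types.

In every word we use, all letters but at most one are of the form $R_t$, $Y_t$ or $Y_t^{\mathsf T}$. Moreover, the letters $Y_t$ all lie on one side of some cut and the letters $Y_t^{\mathsf T}$ on the other. By (6), all subwords have bounded norm, and this remains true after applying $P_t$ to the letters.

For $s\le0$ let $X(s)=\bigoplus_i(P_{-s}f_i)(y_i(s))$. This is a martingale with $X(-\infty)=0$ and $X(0)=X$. By (5),
$$dX=\sum_p\partial_pX\,dM_p,\qquad\|\partial_pX\|\le g(s):=Ce^{\gamma s}.$$
Here $p$ runs over the coordinates of the blocks, and $\partial_pX$ is supported on the block of $p$. For two letters and any operator $Z$, the covariation satisfies
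$$\big\|(dX\,Z\,dX'/ds)_{ij}\big\|\le Cg^2\,\|\Omega_{ij}\|\,\|Z_{ij}\|,\tag{11}$$
where $i,j$ have the types of $X,X'$. For a word $W$, let $W(s)$ be the product of the corresponding martingales, and let $\dot W$ be its Itô drift.

We use two standard tools. First, suppose $A_p(s)$ are adapted matrices of dimension at most $d^C$ with $\int\sum_p\|A_p\|^2\le d^C$. Then, with overwhelming probability, for all $s\le0$,
$$\Big\|\int_{-\infty}^s\sum_pA_p\,dM_p\Big\|\le C\log d\,\Big[\frac1d+\Big(\int_{-\infty}^s\sum_p\|A_p\|^2\Big)^{1/2}\Big].\tag{12}$$
Indeed, let $N$ be the self-adjoint dilation of the integral. Since $\|\Omega\|\le C$, Itô's formula shows that $\operatorname{tr}e^{\lambda N}\exp(-C\lambda^2\int\sum_p\|A_p\|^2)$ is a supermartingale. Apply the maximal inequality, and take a union bound over dyadic values of $\int\sum_p\|A_p\|^2$.

Second, suppose bounded functions $f_n\ge0$ satisfy
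$$f_n(s)\le a+C\int_{-\infty}^sg^2\sum_{j\le n-2}(n-1-j)f_j\qquad(0\le n\le N).\tag{13}$$
Then $f_n\le a\exp(CN^{2/3})$. To see this, apply Gronwall's inequality to $\max_ne^{-\varepsilon n}f_n$, which gives $f_n\le a\exp(\varepsilon N+C\varepsilon^{-2})$, and take $\varepsilon=N^{-1/3}$.

An *envelope* for a family of blocks $W_{ij}$ is a nonnegative vector $u$ with $\|W_{ij}\|\le u_i+u_j$. A block $W_{ij}$ of a word is *outer* if the type of $i$ differs from that of the first letter and the type of $j$ differs from that of the last. For the empty word, it is outer if $i,j$ have different types.

**Lemma 4.** *For each word $W$ there is an adapted, coordinatewise nondecreasing process $u(s)$ such that, with overwhelming probability:*

- *for all $s\le0$, $u(s)$ is an envelope for the outer blocks of every subword of $W(s)$;*
- *$\|u(0)\|\le\mathcal E$ and $\int_{-\infty}^0\|\dot W\|_F\le\mathcal E$.*

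*Proof.* We construct an envelope $u^W$ for each subword by induction on its length $n$, and add the envelopes at the end. We work on the event that (12) holds for the martingale part of every block of every subword. For $n=0$, use (1).

The drift $\dot W$ is a sum of terms $A\,(dX\,W'\,dX'/ds)\,B$. The blocks of $W'$ occurring in (11) are outer. Since $\sum_j\|\Omega_{ij}\|^2\le C$, such a term has Frobenius norm at most
$$Cg^2\|u^{W'}\|.\tag{14}$$
There are $n-1-j$ terms in which $W'$ has length $j$.

The martingale part is a sum of terms $A\,dX\,B$, one for each position $\nu$. If $A$ is no longer than $B$, put
$$v_j^\nu=u_j^A+\Big(\sum_l(u_l^A)^2\|B_{lj}\|^2\Big)^{1/2},$$
where $l$ runs over the blocks of the type of $X$. Then $\|v^\nu\|\le C\|u^A\|$, and for outer $(i,j)$,
$$\Big(\sum_l\|A_{il}\|^2\|B_{lj}\|^2\Big)^{1/2}\le C(v_i^\nu+v_j^\nu).$$
If $B$ is shorter, argue symmetrically. By (12), an envelope for the outer blocks of $W(s)$ is
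$$u_i^W(s)=\int_{-\infty}^s\|\Pi_i\dot W\|_F+C\log d\,\Big[\frac1d+\sum_\nu\Big(\int_{-\infty}^sg^2(v_i^\nu)^2\Big)^{1/2}\Big].$$

Let $f_n(s)$ be the largest norm of these envelopes over subwords of length at most $n$. We have shown that (13) holds with $a=C\log^2d\,(1+f_{\lfloor(N-1)/2\rfloor}(0))$. Hence
$$f_N(0)\le C\log^2d\;e^{CN^{2/3}}\big(1+f_{\lfloor(N-1)/2\rfloor}(0)\big).$$
Iterating $O(\log\log d)$ times gives $f_N(0)\le\mathcal E$ for $N\le10k$. The drift bound follows from (14). ∎

## 6. An approximate solution

For a state $y$, put $y^{(\alpha)}=\sum_{i\in I_\alpha}y_i\in V$. Let $E_1$ be the projection onto $V_0\oplus\bigoplus_{I_1}\mathbb Ry_i$, and let $E_2$ be the projection onto $\bigoplus_{I_2}\mathbb Ry_\xi$. For $\lambda\in\mathbb R^{\mathcal I}$ put $\Delta_\lambda=\sum_{i\in\mathcal I}\lambda_i\Pi_i$.

**Proposition 5.** *With probability $1-o(1)$, the state $y=y(0)$ has the following properties.*

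**(P1)** $\|y^{(1)}-y^{(2)}\|\le\mathcal E$.

**(P2)** $\|(YR)^k\|_F\le\mathcal E$.

**(P3)** $\|E_1\Lambda\|_F\le\mathcal E$ *and* $E_2\Lambda=0$.

**(P4)** *For all $\lambda$,* $\ \big|\operatorname{tr}(\Lambda^{\mathsf T}\Delta_\lambda\Lambda)-\sum_i\lambda_i\langle y_i,Sy_i\rangle\big|\le\mathcal E\|\lambda\|$.

**(P5)** *For all $\lambda$,* $\ \min_{x\in\mathbb R}\sum_{\xi\in I_2}|\lambda_\xi-x|\le C\|\Lambda^{\mathsf T}\Delta_\lambda\Lambda\|_{\rm tr}+d^{1/3}\mathcal E\|\lambda\|$.

**(P6)** *For $i,j$ of type 1, $\|Y_{ij}\|\le d^{-0.4}$. For $J\subset I_2$ and $\Pi_J=\sum_{\xi\in J}\Pi_\xi$,*
$$\|\Pi_JR\Pi_J\|\le C\sqrt{|J|/d}\,\log^2d.$$

**(P7)** *For all $m$ and all $m$-sparse unit vectors $v,w\in\mathbb C^d$, each of the three coordinates of $\sum_\xi y_\xi\overline{\hat v(\xi)}\hat w(\xi)$ has modulus at most $C\sqrt{m/d}\,\log^2d$. Here $y_\xi$ is regarded as a vector in $\mathbb R^3$.*

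The rest of this section proves the proposition.

### 6.1. Reducing products to words

Call a family of blocks *negligible* if, with overwhelming probability, it has an envelope of norm at most $\mathcal E$. This property is preserved by sums of $\log^Cd$ terms and by multiplying blocks by bounded matrices. The following families are negligible:

- all blocks of an operator with bounded Frobenius norm;
- all blocks of a word of length at least 2;
- all blocks of a letter, except the diagonal blocks of its own type;
- the off-diagonal blocks of a scaling.

For words and letters, factor out an end letter when it has the same type as the adjacent index, and apply Lemma 4. For scalings, use (1).

Let $A,B$ be alternating products of $Y_t$ and $R_t$ that end in the same letter, unless one is empty. Let $Z$ be a bounded positive scaling. Reduce $AZB^{\mathsf T}$ from the middle outwards, using
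$$Y_tZY_t^{\mathsf T}=\mathcal M_t(Z)+(\text{a letter of type 2}),\qquad R_tZR_t=e^{-4tS}Z(I-\Pi_0),\tag{15}$$
and continuing each time with the scaling term.

This produces $O(k)$ terms, each of which is a word times a scaling or has bounded Frobenius norm. A one-letter word can only have the type of the first letter of the longer of $A,B$. When $A=B$, there is also a pure scaling. If $A$ contains $j$ letters $Y_t$, this scaling is $O(\mu^j)$ by (7), and for $t=0$ it equals $\mathcal M_0^j(Z)$. The same procedure applies to $A^{\mathsf T}A$.

In particular, suppose $A$ has length $n$ and the type of $i$ differs from that of its first letter. With overwhelming probability,
$$\|\Pi_iA\|_F^2\le C\mu^{n/2}+e_i,\qquad\text{where }\|e\|\le\mathcal E.\tag{16}$$
The analogous bound holds for $\|A\Pi_i\|_F^2$. Both are uniform in $t$.

### 6.2. Proof of (P2)

For $n\le2k$, let $f_n(s)$ be the maximum of $\mathbb E\|W(s)\|_F^2$ over the alternating words $W$ of length $n$ in $Y,R$. The quadratic variation rate of $A\,dX\,B$ in Frobenius norm is at most
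$$Cg^2\sum_i\|A\Pi_i\|_F^2\,\|\Pi_iB\|_F^2.$$
By stationarity, (16) applies to $A(s)$ and $B(s)$ at each fixed time. If the shorter of $A,B$ has length $j$, the expectation of the sum is therefore at most
$$C\mu^{j/2}f_{n-1-j}(s)+\mathcal E(1+\sqrt d\,\mu^{n/4}).$$
Itô's isometry, Cauchy–Schwarz and the drift bound of Lemma 4 now give
$$f_n(s)\le\mathcal E(1+d\mu^{n/4})+C\int_{-\infty}^sg^2\sum_{j<n}\mu^{j/4}f_{n-1-j}.$$
Here and below, exceptional events contribute negligibly to expectations, because all quantities are deterministically at most $d^C$.

The weights $w_n=1+d\mu^{n/8}$ satisfy $w_{n-1-j}\le\mu^{-(j+1)/8}w_n$. Gronwall's inequality for $\max_nf_n/w_n$ gives $f_n\le\mathcal Ew_n$. Since $w_{2k}\le2$,
$$\mathbb E\|(YR)^k\|_F^2\le\mathcal E.\tag{17}$$
Markov's inequality gives (P2).

### 6.3. Proof of (P1), (P3) and (P4)

Write $D$ as $K_0$ plus a letter of type 2, and expand $\Lambda\Lambda^{\mathsf T}=LDL^{\mathsf T}$ using (15). All its off-diagonal blocks are negligible. By (10),
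$$(\Omega_{ij})_{i\ne j}\text{ is negligible.}\tag{18}$$

The same expansion shows that $H_{\xi\xi}$ is negligible and that, up to negligible terms,
$$(HDH^{\mathsf T})_{\xi\xi}=\sum_j\theta_{j+1}^2\mathcal M_0^j(K_0),\qquad
(UDU^{\mathsf T})_{ii}=\sum_j\theta_j^2\mathcal M_0^j(K_0)\quad(i\in I_1).$$
By (7), both sums equal $K+O(\mu^k)$.

The first expression in (8) therefore gives frequency diagonal blocks $D+GKG^{\mathsf T}=Q_\xi$ for $\Lambda\Lambda^{\mathsf T}$, up to negligible terms. The second gives time diagonal blocks $4T_iKT_i=Q_i$, with an additional total Frobenius error of at most $Ck\|(YR)^k\|_F$. It also controls $E_1\Lambda$, because $E_1(I+R)=\Pi_0$. Using (17), we obtain
$$\mathbb E\Big[\sum_{i\in\mathcal I}\|(\Lambda\Lambda^{\mathsf T})_{ii}-Q_i\|^2+\|E_1\Lambda\|_F^2\Big]\le\mathcal E.\tag{19}$$
We already know that $E_2\Lambda=0$. So (19) and (4) give (P3) and (P4).

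Since $\phi(1)=1$ and $\psi(1)=0$, the quadratic variation rate of $\sum_{i\in I_\alpha}dM_i-\Lambda\,d\mathsf B$ is at most $C$ times the bracket in (19), for $\alpha=1,2$. Thus $x=y^{(1)}-y^{(2)}$ has drift $-\frac12Sx$ and expected quadratic variation rate at most $\mathcal E$. Stationarity of $\mathbb E\|x\|^2$ gives $\mathbb E\langle x,Sx\rangle\le\mathcal E$, and (P1) follows.

### 6.4. Proof of (P5)

Let $\mathcal W_1=\{(YR)^j:0\le j<2k\}$ and $\mathcal W_2=\{R(YR)^j:0\le j<2k\}$. For $A,B\in\mathcal W_\alpha$, define a linear map on block-diagonal operators $Z$ of type $\alpha$ by
$$\Gamma_{A,B}(Z)=\big((A^{\mathsf T}ZB)_{\xi\xi}\big)_{\xi\in I_2}.$$
Measure such maps by the seminorm
$$|\Gamma|=\sup_{\|Z\|_F\le1}\ \min_{\Xi\in\mathbb R^{3\times3}}\sum_\xi\|\Gamma(Z)_\xi-\Xi\|.$$

**Claim.** With probability $1-o(1)$, all these maps satisfy $|\Gamma_{A,B}|\le d^{1/3}\mathcal E$.

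*Proof.* First let $A=B=I$. Each entry of $Z_{\xi\xi}$ is a constant, plus $O(1/d)$ from $V_0$, plus a sum $d^{-1}\sum_xc_xe^{4\pi\mathrm ix\xi/d}$ with $\sum|c_x|^2\le C$. Doubling on $\mathbb Z_d$ is at most two-to-one, so Parseval's identity gives $|\Gamma_{I,I}|\le C$.

For any other pair, apply Itô's formula to $\Gamma_{A,B}(s)$, which vanishes at $s=-\infty$. Let $\|Z\|_F\le1$. We repeatedly use $\sum_\xi\|X_{\xi\xi}\|\le\|X\|_{\rm tr}$. There are four kinds of terms.

*(a) Covariations within one word.* We have $\|\dot A^{\mathsf T}ZB\|_{\rm tr}\le C\|\dot A\|_F$, and likewise for $B$. By Lemma 4, these terms contribute at most $\mathcal E$.

*(b) Covariations between the words, at different blocks.* Write $A=A_1XA_2$ and $B=B_1X'B_2$. Put $Z'=A_1^{\mathsf T}ZB_1$, so that $\|Z'\|_F\le C$. Let $v(s)$ be an envelope of least norm for the off-diagonal blocks of $\Omega(s)$.

By (11), the off-diagonal blocks of $dX^{\mathsf T}Z'dX'/ds$ are bounded by $Cg^2(v_i+v_j)\|Z'_{ij}\|$. Split them into two parts accordingly, and sum the trace norms of the block rows of one part and the block columns of the other. The total is at most $Cg^2\|v\|\|Z'\|_F$. By (18), stationarity and Markov's inequality, $\int g^2\|v\|\le\mathcal E$ with probability $1-o(1)$. So these terms contribute at most $\mathcal E$.

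*(c) Covariations between the words, at the same block.* Here $X,X'$ have the same type $\alpha'$, and $A_2,B_2\in\mathcal W_{\alpha'}$. The term equals $\Gamma_{A_2,B_2}(Z'')$, where $Z''$ is block diagonal of type $\alpha'$ and $\|Z''\|_F\le Cg^2$. It contributes at most $C\int g^2|\Gamma_{A_2,B_2}|$.

*(d) The martingale part.* Let $u(s)$ be the sum of the envelopes from Lemma 4 for all the words involved. Put $\vartheta=d^{-1/3}$, and call an index $j$ *live* at time $s$ if $u_j(s)\le\vartheta$. At most $d^{2/3}\mathcal E$ indices ever cease to be live, and none becomes live again.

The part of $Z$ on non-live blocks has trace norm at most $d^{1/3}\mathcal E$. Its contribution to $\Gamma_{A,B}(s)Z$ is therefore acceptable, and we discard it before applying Itô's formula.

Give the domain and range of $\Gamma_{A,B}$ their Euclidean norms. The martingale part has operator norm at most $\mathcal E$, since this holds for $\Gamma_{A,B}$ and, by Lemma 4 and (11), for its integrated drift. By Cauchy–Schwarz, the non-live outputs $\xi$ contribute at most $d^{1/3}\mathcal E$.

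On the remaining indices, the martingale agrees with the one obtained by restricting its integrand at every time to live inputs $j$ and live outputs $\xi$. For $A=A_1XA_2$ and a coordinate $p$ in block $i$, that integrand is
$$Z\longmapsto\Big(((A_2)_{i\xi})^{\mathsf T}(\partial_pX)^{\mathsf T}\sum_j((A_1)_{ji})^{\mathsf T}Z_{jj}B_{j\xi}\Big)_\xi.$$
Its norm is at most $Cg\vartheta$, by the bound $\|B_{j\xi}\|\le2\vartheta$ and Cauchy–Schwarz. Its norm is also at most $Cg(\vartheta+u_i)^2$, by the envelopes for $A_1,A_2$ and the bound $\|B\|\le C$. Letters of $B$ are treated symmetrically. Now
$$\sum_i\min\{\vartheta,(\vartheta+u_i)^2\}^2\le C(d\vartheta^4+\vartheta\|u\|^2)\le d^{-1/3}\mathcal E.$$
By (12), the restricted martingale has operator norm at most $d^{-1/6}\mathcal E$. Summing over $\xi$ costs a factor $\sqrt d$, so it contributes at most $d^{1/3}\mathcal E$.

Let $f_n(s)$ be the maximum of $|\Gamma_{A,B}(s)|$ over pairs of total length $n$. We have proved (13) with $a=d^{1/3}\mathcal E$, and the claim follows. ∎

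Split $\Delta_\lambda$ into its two types and expand $L^{\mathsf T}\Delta_\lambda L$. Whenever the first letter of a word has the same type as the middle operator, absorb it into that operator. Every term is then covered by the claim, unless the middle operator has type 2 and one of the words is empty.

If both words are empty, the $\xi$ block is $\lambda_\xi I$. If exactly one is empty, the other has negligible $(\xi,\xi)$ blocks, and Cauchy–Schwarz bounds the contribution by $\mathcal E\|\lambda\|$. Hence there is a symmetric matrix $\Xi$, depending on $\lambda$, with
$$\sum_\xi\|(L^{\mathsf T}\Delta_\lambda L)_{\xi\xi}-\lambda_\xi I-\Xi\|\le d^{1/3}\mathcal E\|\lambda\|.$$
Since $cT\le D\le CT$, this yields
$$\sum_\xi\|T_\xi(\lambda_\xi I+\Xi)T_\xi\|\le b:=C\|\Lambda^{\mathsf T}\Delta_\lambda\Lambda\|_{\rm tr}+d^{1/3}\mathcal E\|\lambda\|.\tag{20}$$

Write $\Xi=\Xi^\circ-xI$ with $\Xi^\circ$ traceless. Let $q(\Xi^\circ,\omega)$ be the squared Frobenius norm of the traceless part of the compression of $\Xi^\circ$ to $\omega^\perp$. A symmetric matrix whose compression to every plane is scalar is itself scalar. Hence $\mathbb E\,q$ is a positive definite quadratic form in $\Xi^\circ$.

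Apply the concentration bound (21) below to the finitely many coefficients of $q$. With probability $1-o(1)$, we get $\sum_\xi q\ge cd\|\Xi^\circ\|^2$ for all $\Xi^\circ$. Since $q\le C\|\Xi^\circ\|^2$, also $\sum_\xi\sqrt q\ge cd\|\Xi^\circ\|$. Now (20) gives $d\|\Xi^\circ\|\le Cb$, and then $\sum_\xi|\lambda_\xi-x|\le Cb$. This is (P5).

### 6.5. Proof of (P6) and (P7)

Let $f_i$ be smooth real functions with mean zero and bounded $C^1$ norm. The martingale representation of Section 5 for $\sum_ic_if_i(y_i)$ has total quadratic variation at most $C\sum_ic_i^2$. Therefore
$$\mathbb E\exp\Big(\sum_ic_if_i(y_i)\Big)\le\exp\Big(C\sum_ic_i^2\Big).\tag{21}$$
By (1), the entries of $Y_{ij}$ for $i,j$ of type 1 are such sums with coefficients $O(1/d)$. A union bound gives the first part of (P6).

Next let $(\epsilon_x)_{x\in\mathbb Z_d}$ be any random vector that is subgaussian in the sense of (21). We claim that, with probability $1-o(1)$, for all $m$ and all $m$-sparse unit vectors $v,w$,
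$$\Big|\sum_x\epsilon_x\hat v(x)\hat w(x)\Big|\le C\sqrt{m/d}\,\log^2d.\tag{22}$$
This is the chaining argument of [RV]. The process has subgaussian increments for the metric $\|\hat v-\hat v'\|_\infty+\|\hat w-\hat w'\|_\infty$, whose diameter is $O(\sqrt{m/d})$. Since $\|v\|_1,\|w\|_1\le\sqrt m$, Maurey's sampling argument bounds the metric entropy at scale $\tau$ by $C(m/d)\tau^{-2}\log^2d$. For $\tau<d^{-2}$, use the volume bound $Cd\log(C/\tau)$ instead. Dudley's inequality in its tail form, with a union bound over $m$, gives (22).

Taking $\epsilon$ to be a coordinate of $(y_\xi)$ gives (P7). For the rest of (P6), note that
$$\langle(a,b),R(a',b')\rangle=-\operatorname{Re}\sum_x\big(\epsilon_xa(x)a'(x)+\epsilon'_xb(x)b'(x)\big),$$
where $\epsilon_x,\epsilon'_x$ are the conjugated squares of the entries of $y^{(1)}$. Their real and imaginary parts satisfy (21). The components of a vector in the range of $\Pi_J$ are Fourier transforms of $|J|$-sparse vectors, so (22) applies. This completes the proof of Proposition 5. ∎

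## 7. Passing to an exact solution

Fix a state satisfying (P1)–(P7). The rest of the proof is deterministic. Put
$$\eta=d^{-0.01},\qquad m_0=\lfloor d/\log^5d\rfloor,\qquad\sigma=\log^{-3}d,\qquad\|w\|_4=\Big(\sum_{i\in\mathcal I}\|w_i\|^4\Big)^{1/4}.$$
Let $z^0\in\mathcal A$ agree with $y^{(1)}$ outside $V_0$.

For the next three lemmas, fix $z\in\mathcal A$ with $\|z-z^0\|_4\le d^{0.02}$. Call $i\in\mathcal I$ *good* if $\|z_i-y_i\|\le\eta/8$. All other indices, including $0$, are *bad*. By (P1),
$$\#\{\text{bad indices}\}\le Cd^{0.12},\qquad\sum_{i\in\mathcal I}\|z_i-y_i\|^2\le Cd^{0.54}.\tag{23}$$
Let $\mathcal N_\alpha$ be the sum of the lines $\mathbb Rz_i$ over good indices of type $\alpha$ and the whole blocks $V_i$ over bad ones. Its projection $E'_\alpha$ satisfies $\|E'_\alpha-E_\alpha\|_F\le Cd^{0.27}$. Let $P$ be the projection onto $\mathcal T=(\mathcal N_1+\mathcal N_2)^\perp$.

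**Lemma 6.** *The addition map $\mathcal J:\mathcal N_1\oplus\mathcal N_2\to V$ has at most $d^{0.55}$ singular values below $c/k$, counting its kernel. Moreover, $\|\Lambda-P\Lambda\|_F\le d^{0.28}$.*

*Proof.* On the span of the corresponding singular vectors, $\|v_1+v_2\|\le(2c/k)\|v_2\|$. The second components therefore form a subspace of $\mathcal N_2$ of the same dimension, on which $\|v-E_1'v\|\le(2c/k)\|v\|$.

Put $W=RY^{\mathsf T}$, so that $W-I=RG^{\mathsf T}-(I+R)$. Since $G^{\mathsf T}E_2=0$ and $(I+R)E_1=\Pi_0$, the operator
$$Z=RG^{\mathsf T}E_2'-(I+R)E_1'$$
has Frobenius norm at most $Cd^{0.27}$. For a unit vector $v$ in our subspace, (6) gives
$$1\le\|W^kv\|+Ck\|Wv-v\|\le\|W^kv\|+Ck\|Zv\|+Cc.$$
Choose $c$ small, square, and sum over an orthonormal basis. By (P2), the dimension is at most $\mathcal E+Ck^2d^{0.54}\le d^{0.55}$.

By (P3), $\|\mathcal J^{\mathsf T}\Lambda\|_F\le Cd^{0.27}$. Splitting the range of $\mathcal J$ into its large and small singular directions gives $\|\Lambda-P\Lambda\|_F\le Ckd^{0.27}+Cd^{0.275}$. ∎

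A *multiplier* is a family $r=(r_i)_{i\in\mathcal I}$ with $r_i\in V_i$, such that $r_i=\lambda_iz_i$ for good $i$. We set $\lambda_i=0$ for bad $i$, and define
$$\|r\|^2=\sum_i\|r_i\|^2,\qquad h(r)=(I-\Pi_0)\sum_ir_i.$$
The *trivial multiplier* $r^*$ equals $-z_i$ on $I_1$ and $z_\xi$ on $I_2$. It satisfies $h(r^*)=0$.

**Lemma 7.** *There is an absolute $c_1>0$ such that $\|h(r)\|\le c_1\|r\|$ implies*
$$\sum_{\xi\in I_2\text{ good}}|\lambda_\xi|\ge c\sqrt{m_0}\,\|r\|.$$

*Proof.* Let $p=\sum_{\xi\in I_2}r_\xi$. The hypothesis gives $\|p\|\ge\|r\|/3$. In this proof use the inner product $\langle\Sigma\,\cdot,\cdot\rangle$, and normalize $\|p\|=1$. Both block decompositions remain orthogonal. The operators $R$ and $G^{\mathsf T}$ are self-adjoint, with $\|R\|\le1$ and $0\le G^{\mathsf T}\le2-\delta$.

Let $v$ be the projection of $p$ onto the bad blocks of type 1. On the good frequency blocks, $G^{\mathsf T}p$ has total norm $O(\eta)$. By (1) and (23), the spans of the bad blocks of the two types are almost orthogonal. Hence $\langle v,G^{\mathsf T}p\rangle=o(1)$. Also, (P6) and (23) give $\langle v,G^{\mathsf T}v\rangle=\|v\|^2+o(1)$.

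The operator $Z=I-G^{\mathsf T}/(2-\delta)$ satisfies $0\le Z\le I$. By Cauchy–Schwarz,
$$\|v\|^2=\langle v,Zp\rangle+o(1)\le\Big(\frac{1-\delta}{2-\delta}\Big)^{1/2}\|v\|+o(1).$$
Thus $\|v\|^2\le\frac12-\frac\delta4+o(1)$.

On a good block of type 1, we have $p_i=h(r)_i-\lambda_iz_i$. Hence $R(p-v)=-(p-v)+O(c_1+\eta)$. For small $c_1$, it follows that
$$\langle p,Rp\rangle\le2\|v\|^2-1+O(c_1+\eta)\le-\delta/4.$$

Let $J$ consist of the bad frequencies and the $m_0$ good frequencies with largest $\|p_\xi\|$. By (P6), $\|\Pi_JR\Pi_J\|=o(1)$. So $\|p-\Pi_Jp\|\ge c$. On the other hand, the choice of $J$ gives
$$\|p-\Pi_Jp\|\le m_0^{-1/2}\sum_{\xi\text{ good}}\|p_\xi\|.$$
Since $\|p_\xi\|\le C|\lambda_\xi|$ for good $\xi$, the lemma follows. ∎

**Lemma 8.** *Suppose $\|r\|=1$, $\operatorname{dist}(r,\mathbb Rr^*)\ge1/2$ and $\|h(r)\|\le\sigma$. Then the form $\langle w,\Delta_\lambda w\rangle$ is negative definite on a subspace of $\mathcal T$ of dimension at least $cm_0$. Moreover, some $w\in\mathcal T$ satisfies*
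$$\|w\|_4=1,\qquad\langle w,\Delta_\lambda w\rangle\le-\sigma.$$

*Proof.* Lemma 7 applies to $r-xr^*$ for every real $x$. Thus $\sum_\xi|\lambda_\xi-x|\ge c\sqrt{m_0}$ for every $x$. Since $\|\lambda\|\le C$, (P5) gives
$$\|\Lambda^{\mathsf T}\Delta_\lambda\Lambda\|_{\rm tr}\ge c\sqrt{m_0}.$$
By (P4) and (23),
$$\operatorname{tr}(\Lambda^{\mathsf T}\Delta_\lambda\Lambda)=\langle h(r),Sz\rangle+O(d^{0.27})=O(\sigma\sqrt d)=o(\sqrt{m_0}).$$
By Lemma 6, replacing $\Lambda$ with $P\Lambda$ changes this operator by $O(d^{0.28})$ in trace norm. Therefore the negative eigenvalues of $\Theta=\Lambda^{\mathsf T}P\Delta_\lambda P\Lambda$ have sum at most $-c\sqrt{m_0}$. As $\|\Theta\|_F\le C$, there are at least $cm_0$ of them. This proves the first assertion.

Let $w$ be the image under $P\Lambda$ of a standard Gaussian vector in the negative spectral subspace of $\Theta$. Then $\mathbb E\langle w,\Delta_\lambda w\rangle\le-c\sqrt{m_0}$, while Lemma 3 gives $\mathbb E\|w\|_4^2\le C\sqrt d$. Hence $\langle w,\Delta_\lambda w\rangle+\sigma\|w\|_4^2$ has negative expectation. Normalize a realization for which it is negative. ∎

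**Proposition 9.** *There is $z\in\mathcal Z$ with $\|z-z^0\|_4\le d^{0.02}$ and $\|z_i-y_i\|\le\eta$ for all $i\in\mathcal I$.*

*Proof.* Define spherical caps and an error function by
$$\mathcal C_i=\{v\in V_i:\|v\|=\rho_i,\ \|v-y_i\|\le\eta\},\qquad F(z)=\sum_{i\in\mathcal I}\operatorname{dist}(z_i,\mathcal C_i)^2.$$
We have $|\|y_i\|-\rho_i|\le1/d$. So within distance $\eta/4$ of $y_i$, the nearest point of $\mathcal C_i$ is the radial projection. By (P1), $F(z^0)\le\mathcal E$.

Choose $z\in\mathcal A$ minimizing
$$F(z)^{1/4}+d^{-0.015}\|z-z^0\|_4.\tag{24}$$
Then $F(z)\le\mathcal E$ and $\|z-z^0\|_4\le d^{0.02}$. Suppose that $e:=F(z)^{1/2}>0$.

Let $r_i$ be $z_i$ minus a nearest point of $\mathcal C_i$. Then $r$ is a multiplier of norm $e$, with $\lambda_i=1-\rho_i/\|z_i\|$ for good $i$. Since $\|z_i\|^2-\rho_i^2=2\langle r_i,z_i\rangle-\|r_i\|^2$, identity (2) gives $|\langle r,r^*\rangle|\le e^2/2$. As $\|r^*\|\ge\sqrt d$, we have $\operatorname{dist}(r/e,\mathbb Rr^*)\ge1/2$. Write $h=h(r)$.

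*Case 1: $\|h\|>\sigma e$.* Keeping the nearest points fixed gives
$$F(z-\tau h/\|h\|)\le e^2-2\tau\|h\|+2\tau^2.$$
So $F^{1/4}$ initially decreases at rate at least $\sigma/(2\sqrt e)\ge1/\mathcal E$. The penalty in (24) increases at rate at most $2d^{-0.015}$. This contradicts minimality.

*Case 2: $\|h\|\le\sigma e$.* Take $w$ from Lemma 8, applied to $r/e$, and put $\tau=d^{-0.012}\sqrt e\le\eta/8$. The move $z\mapsto z+\tau w$ fixes every bad block. On a good block it increases the squared norm by $\tau^2\|w_i\|^2$. Taylor expansion of $x\mapsto(\sqrt x-\rho_i)^2$ gives
$$F(z+\tau w)\le e^2-\sigma e\tau^2+C\tau^4\le e^2-\tfrac12\sigma e\tau^2.$$
Thus $F^{1/4}$ decreases by at least $\sigma d^{-0.012}\tau/8$, while the penalty increases by at most $d^{-0.015}\tau$. This again contradicts minimality.

Hence $F(z)=0$. ∎

## 8. Proof of Theorem 1

Proposition 9 and Section 2 already give an ETF. To find a smooth point, we use the following second-order regularity theorem [AS, Chapter 20].

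> Let $f$ be a smooth map between Euclidean spaces with $f(z)=0$, and suppose $df_z$ has corank $n$. Suppose that, for every nonzero $\lambda$ orthogonal to the image of $df_z$, the form $\langle\lambda,d^2f_z\rangle$ on $\ker df_z$ has negative index at least $n$. Then there are zeros of $f$ arbitrarily close to $z$ at which $df$ is surjective.

Let $\mathcal H=\{\lambda\in\mathbb R^{\mathcal I}:\sum_{I_1}\lambda_i=\sum_{I_2}\lambda_\xi\}$. By (2), the map $f(z)=(\|z_i\|^2-\rho_i^2)_i$ sends $\mathcal A$ to $\mathcal H$. Take $z$ from Proposition 9.

If $\lambda\in\mathcal H$ is orthogonal to the image of $df_z$, then the multiplier $r_i=\lambda_iz_i$ satisfies $h(r)=0$. After adding a component in $V_0$, it determines an element of $\ker\mathcal J$, injectively in $\lambda$. So the corank is at most $d^{0.55}$ by Lemma 6.

Since $\lambda\in\mathcal H$ and $1\le\rho_i^2\le2$, we have $\operatorname{dist}(r,\mathbb Rr^*)\ge\|r\|/\sqrt2$. Vectors in $\mathcal T$ vanish on bad blocks and lie in $\ker df_z$. For $\lambda\ne0$, Lemma 8 therefore gives negative index at least $cm_0>d^{0.55}$.

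We conclude that there is $z'\in\mathcal Z$ at which $df$ is surjective, with $\|z'_i-y_i\|\le2\eta$ for all $i$. Since $|I_1|=d+\lfloor(d-1)/2\rfloor$, the set $\mathcal Z$ is near $z'$ a manifold of dimension
$$2|I_1|-(|I_1|+d-1)=\lceil d/2\rceil.$$
Let $\Phi$ be an ETF above $z'$. The torus fibre adds $d$ dimensions, which proves assertion 2.

By (3), $\Phi^*\Phi-I$ is a $2\times2$ array of Fourier multipliers whose symbols are linear in $z'_\xi$. Replacing $z'_\xi$ with $y_\xi$ changes it by $O(\eta)$ in operator norm. After this replacement, (P7) bounds its quadratic form on $m$-sparse unit vectors by $C\sqrt{m/d}\,\log^2d$. This proves assertion 1. ∎
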